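# The magic manifold is the smallest orientable hyperbolic 3-manifold with three cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the magic manifold, the complement of the alternating three-chain link, is the unique orientable hyperbolic 3-manifold of least volume with three cusps. This was conjectured by Agol. We also show that an orientable hyperbolic 3-manifold with $n\ge5$ cusps has volume greater than $1.84\,n$.

## 1. Introduction

Hyperbolic 3-manifolds are assumed complete, orientable and of finite volume. Let $v_3=1.0149\ldots$ and $v_8=3.6638\ldots$ be the volumes of the regular ideal tetrahedron and octahedron.

Martelli, Petronio and Roukema [MPR] study a sequence $M_1,\dots,M_5$ of link complements, each a Dehn filling of the next. It begins with the figure-eight knot complement, the Whitehead link complement and the *magic manifold* $M_3$. The last of these is the complement of the link $6^3_1$ and has volume $5.33348\ldots$. Each $M_n$ is conjectured to have least volume among $n$-cusped manifolds; for $n\ge3$ the conjecture is due to Agol [Ag1].

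The case $n=1$ was proved by Cao and Meyerhoff [CM], $n=2$ by Agol [Ag1], and $n=4$ by Yoshida [Yo]. The case $n=3$ has remained open. Agol's theorem gives the lower bound $v_8$, and Zhang [Zh] obtained partial results under a hypothesis on the sutured guts of the manifold. For general $n$, Adams [Ad2] proved the lower bound $nv_3$.

**Theorem A.** *Every hyperbolic 3-manifold with at least three cusps has volume at least $\operatorname{vol}(M_3)=5.33348\ldots$. Equality holds only for the magic manifold.*

The first step of the proof also improves Adams's bound.

**Theorem B.** *Every hyperbolic 3-manifold with $n\ge5$ cusps has volume at least $\pi v_3\,n/\sqrt3>1.84\,n$.*

For $n=5$ this gives $9.20$, against the conjectured value $10.149\ldots$. We do not settle that case.

The key observation is that the group of a small three-cusped manifold is generated by two of its cusp subgroups. The manifold therefore has an involution, and this forces the largest horoballs in each cusp diagram to form a lattice. Planar geometry then determines the three lattices exactly.

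Proposition 3.1 is a two-cusp analogue of Agol's theorem on bicuspid groups [Ag2], which rests on the paradoxical decompositions of Culler and Shalen [CS]. Agol suggested there that a more direct argument should exist; ours uses amenability. The disc-packing and overlap estimates follow the tradition of [Ad2], [CM] and [GMM]. The only computer-assisted input is the theorem (F2) quoted below. All other numerical statements are evaluations of elementary functions.

## 2. Preliminaries

We use the following results.

**(F1)** (Böröczky [Bö]; see [Ad2].) Embedded horocusps with disjoint interiors in a hyperbolic 3-manifold $M$ have total volume at most $\frac{\sqrt3}{2v_3}\operatorname{vol}(M)$.

**(F2)** (Gabai, Haraway, Meyerhoff, N. Thurston and Yarmola [GHMTY, Theorem 1.1].) Either each cusp of $M$ has an embedded horocusp of volume greater than $2.62$, or $M$ is a filling of one of sixteen listed manifolds. One of these is $M_3$, and the others have two cusps.

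**(F3)** (See [Th, Example 6.8.2], [BGR], [AS, §3.1].) The magic manifold is the quotient of $\mathbb H^3$ by the principal congruence subgroup of level $\omega$ in $\mathrm{PSL}_2(\mathbb Z[\omega])$, where $\omega=(1+\sqrt{-7})/2$.

**(F4)** (Furstenberg, Zimmer [Zi, §4.3].) A discrete group $G<\mathrm{PSL}_2(\mathbb C)$ acts amenably on $\widehat{\mathbb C}$ with its Lebesgue measure class. Consequently, for every nonempty compact metrizable $G$-space $K$, there is a measurable, almost everywhere equivariant map from $\widehat{\mathbb C}$ to the probability measures on $K$.

For horoballs $Q,R$ with distinct centres, put $\lambda(Q,R)=e^{\delta/2}$, where $\delta$ is their signed distance. Thus $\lambda=1$ means that they are tangent.

A *view from* a horoball $B$ is a choice of upper half-space coordinates $(z,t)$ in which $B=\{t\ge1\}$. Another horoball $Q$ then has a centre $z(Q)\in\mathbb C$ and Euclidean diameter $\lambda(B,Q)^{-2}$, and
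$$\lambda(Q,R)=\lambda(B,Q)\,\lambda(B,R)\,|z(Q)-z(R)|.\tag{1}$$

Suppose that the stabilizer $T$ of $B$ in a torsion-free Kleinian group has rank two. Then $T$ acts as a lattice of translations of covolume $2h$, where $h=\operatorname{vol}(B/T)$. Rescaling $B$ so that $h$ is multiplied by $a$ multiplies every $\lambda(B,Q)^2$ by $a^{-1/2}$.

If $x=\lambda(B,Q)^{-2}\ge1$, then
$$\operatorname{vol}(B\cap Q)=\int_1^x\frac{\pi t(x-t)}{t^3}\,dt=\pi\psi(x),\qquad \psi(x):=x-1-\log x.\tag{2}$$

Write $U(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix}$ and $L(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix}$. The next lemma is a form of the rigidity of the thrice-punctured sphere [Ad1].

**Lemma 2.1 (Midpoints).** *Let $\Gamma$ be a torsion-free lattice, and let $B,Q,Q',F$ be horoballs centred at distinct parabolic fixed points. Suppose that the stabilizers of $B$ and of $F$ each contain an element taking $Q$ to $Q'$. Then, in a view from $B$, the point $z(F)$ is the midpoint of $z(Q)$ and $z(Q')$.*

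*Proof.* Put $z(Q)=0$ and $z(Q')=a$, so that $U(a)\in\Gamma$. Let $g$ fix $F$ and take $Q$ to $Q'$. Then $U(-a)g$ fixes $Q$, so $g=U(a)L(b)$ for some $b$. We have $b\ne0$ because $g$ fixes $z(F)$. Since $g$ is parabolic, its trace $2+ab$ equals $-2$. Its fixed point is then $a/2$. ∎

## 3. Two small cusps generate a lattice

**Proposition 3.1.** *Let $B,B'$ be horoballs with distinct centres whose stabilizers $T,T'$ in a torsion-free Kleinian group have rank two. Put $h=\operatorname{vol}(B/T)$ and $h'=\operatorname{vol}(B'/T')$. If $G=\langle T,T'\rangle$ has infinite covolume, then*
$$\lambda(B,B')^2\sqrt{hh'}\ \ge\ \pi/2 .$$

*Proof.* We first show that $G=T*T'$. Take a compact aspherical core $C$ of $\mathbb H^3/G$ with a boundary torus for each rank-two cusp [Mc]. Since $G$ is nonelementary and has infinite covolume, $\partial C$ also has a component of genus at least two.

The Betti number $b_1(C)$ is at least the total genus of $\partial C$, hence at least $3$. So $T$ and $T'$ are not conjugate in $G$, and they give two different boundary tori. As $G$ has four generators, it follows that $b_1(C)=4$.

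Next, $\chi(C)=\frac12\chi(\partial C)\le-1$, so $b_2(C)\le2$. The two tori are independent in $H_2(C;\mathbb Q)$ because $\partial C$ has another component. Therefore $T*T'\to G$ is an isomorphism on rational $H_1$ and is onto on rational $H_2$. By Stallings's theorem [St], its kernel lies in every term of the rational lower central series. The right-angled Artin group $\mathbb Z^2*\mathbb Z^2$ is residually torsion-free nilpotent [DK], so the kernel is trivial.

Now let $K$ be the set of functions $\xi:G\to\{0,1\}$ such that, for all $g\in G$,
$$\sum_{t\in T}\xi(gt)\le1,\qquad \sum_{t\in T'}\bigl(1-\xi(gt)\bigr)\le1 .$$
These are the orientations of the Bass–Serre tree with at most one outgoing edge at each vertex. The set $K$ is compact, metrizable and invariant under left translation. It is nonempty, since we can orient all edges towards one vertex.

Let $z\mapsto\nu_z$ be the map given by (F4), and put $f(z)=\int\xi(1)\,d\nu_z(\xi)\in[0,1]$. By equivariance, almost everywhere
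$$\sum_{t\in T}f(tz)\le1,\qquad\sum_{t\in T'}\bigl(1-f(tz)\bigr)\le1 .$$

The quantity $\lambda(B,B')^2\sqrt{hh'}$ is unchanged by rescaling either horoball. So we may assume that $h=h'$, that $B=\{t\ge1\}$, and that $B'$ has centre $0$ and diameter $1$. Integrate the first inequality over $\mathbb C/T$. Do the same with the second in the coordinate $-1/z$. Adding the results gives
$$4h\ \ge\ \int_{\mathbb C}\bigl(f+(1-f)|z|^{-4}\bigr)\,dA\ \ge\ \int_{\mathbb C}\min(1,|z|^{-4})\,dA=2\pi .\qquad∎$$

*Proof of Theorem B.* Every finite cover of $M$ has at least five cusps, and hence $b_1\ge5$. So any two cusp subgroups generate a subgroup of infinite index. By Proposition 3.1, the $n$ horocusps of volume $\pi/2$ are embedded and have disjoint interiors. Now apply (F1). ∎

## 4. Normalization and the involution

Hyperbolic Dehn filling decreases volume [Th], so it suffices to prove Theorem A for exactly three cusps. From now on, $M=\mathbb H^3/\Gamma$ has three cusps and
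$$\operatorname{vol}(M)\le\operatorname{vol}(M_3)<5.3335 .$$
Put $c=2.62$. By (F2), we may assume that each cusp, taken alone, has an embedded horocusp of volume greater than $c$. We must show that $M$ is the magic manifold.

Choose a $\Gamma$-orbit of horoballs for each cusp. Call these the *balls* of *colours* $1,2,3$, and let $h_1,h_2,h_3$ be the corresponding volumes. A *$jk$-edge* is the $\Gamma$-orbit of a pair of balls of colours $j$ and $k$.

We choose the three scales so that, for each $j\ne k$, the least value of $\lambda$ on $jk$-edges is $1$. Fix a $jk$-edge $e_{jk}$ with $\lambda=1$. Label the cusps so that $h_1\ge h_2\ge h_3$, and put
$$P=h_2h_3 .$$

Let $\Lambda_k$ be the translation lattice in a view from a ball of colour $k$. Our assumption on the cusps and formula (1) give
$$\lambda(Q,R)^2>c/h_j\quad\text{for distinct balls }Q,R\text{ of colour }j,\tag{3}$$
$$|\tau|^2>c/h_j\quad\text{for }0\ne\tau\in\Lambda_k\text{ and }j\ne k.\tag{4}$$

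**Lemma 4.1.** *We have $h_1+h_2+h_3\le4.551$ and $P>1.134$. Moreover*
$$0.866\le h_3\le1.517,\qquad h_2\le1.843,\qquad h_1\le2.421,\qquad h_1h_3\le2.589 .$$

*Proof.* By (F1), disjoint embedded horocusps have total volume at most $4.551$. A planar lattice with shortest vector $b$ has covolume at least $\frac{\sqrt3}{2}|b|^2$. Thus (4) gives $P>\frac{\sqrt3}{4}c$, and so $h_2+h_3>2.13$.

The horocusps of volumes $\min(h_j,c)$ are embedded and have disjoint interiors. If $h_1>c$, their total volume would exceed $c+2.13>4.551$. Hence $h_1\le c$, and the bound on the sum follows.

In a view from a ball of colour $3$, the edges $e_{13}$ and $e_{23}$ give two $\Lambda_3$-orbits of points at mutual distances at least $1$. The density bound for disc packings gives $2h_3\ge\sqrt3$. The remaining bounds follow, the last from $h_1h_3\le h_3(4.551-2h_3)$. ∎

Let $(B_2,B_3)$ represent $e_{23}$, and let $T_2,T_3$ be the stabilizers of these balls.

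**Lemma 4.2.** $\Gamma=\langle T_2,T_3\rangle$.

*Proof.* We have $\sqrt P\le\frac12(h_2+h_3)\le1.517<\pi/2$. By Proposition 3.1, the subgroup $\langle T_2,T_3\rangle$ defines a finite cover of $M$. This cover has $b_1\le4$, so it has at most four cusps. Cusps $2$ and $3$ each have a lift of degree one. If the cover were nontrivial, it would have at least $2+2+1$ cusps. ∎

Let $\iota$ be the half-turn about the geodesic joining the centres of $B_2$ and $B_3$. It acts by inversion on $T_2$ and $T_3$, so it normalizes $\Gamma$. It preserves cusps $2$ and $3$, hence also cusp $1$. Thus it permutes the balls of each colour and the edges of each type.

In a view from a ball of colour $k$, consider the balls joined to it by the two edges $e_{jk}$, $j\ne k$. After a translation, their centres form a set
$$X_k=\Lambda_k\cup(v+\Lambda_k).$$
Call the points of $\Lambda_k$ *even* and the others *odd*.

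**Lemma 4.3.** *If both edges $e_{jk}$, $j\ne k$, are $\iota$-invariant, then $X_k$ is a lattice of covolume $h_k$.*

*Proof.* Each of these edges has a representative $(B,Q)$ with $B\in\{B_2,B_3\}$. By invariance, some $t\in\Gamma$ fixing $B$ satisfies $t\iota Q=Q$. Then $t\iota$ is the half-turn about the geodesic joining the centres of $B$ and $Q$. Conjugating, we see that the half-turn associated with every representative lies in $\Gamma\iota$. The product of the half-turns about the vertical lines over $0$ and $v$ therefore lies in $\Gamma$. Hence $2v\in\Lambda_k$. ∎

## 5. The shortest edges are invariant and unique

The edge $e_{23}$ is invariant by construction.

**Lemma 5.1.** *The edge $e_{13}$ is $\iota$-invariant. Hence $X_3$ is a lattice.*

*Proof.* Suppose not. View from $B_3$ with $B_2$ at $0$, so that $\iota(z)=-z$. There are balls of colour $1$ tangent to $B_3$ at all points of two distinct cosets $\pm v+\Lambda_3$.

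Put $r=\frac12\sqrt{c/h_1}\in[\frac12,1)$. By (1) and (3), the open discs of radius $r$ about $\pm v$ and of radius $1-r$ about $0$ embed disjointly in $\mathbb C/\Lambda_3$. This torus has area $2h_3$, so
$$4.551\ \ge\ h_1+2h_3\ \ge\ \phi(r):=\frac{c}{4r^2}+2\pi r^2+\pi(1-r)^2 .$$
But $\phi(0.62)>4.572$, $|\phi'(0.62)|<0.1$ and $\phi''>6\pi$. Hence $\phi>4.57$ everywhere, a contradiction. ∎

Once $X_k$ is a lattice, there is little room for other large balls. Let $d_k\ge1$ be the length of a shortest odd vector of $X_k$, and put
$$\mu_j=c/h_j-1>0.08,\qquad g(h)=\max(h^2,\ 2.023h-1).$$

**Lemma 5.2.** *Let $k\in\{2,3\}$, and suppose that $X_k$ is a lattice. Then*
$$d_k^2\le\tfrac12h_k\,(y+1/y)\quad\text{for some }y\in[\tfrac{\sqrt3}2,\ 2P/c].\tag{5}$$
*For $j\ne k$ and any $jk$-edge other than $e_{jk}$, the number $q=\lambda^{-2}$ satisfies*
$$4q\le h_k^2/d_k^2+d_k^2,\tag{6}$$
$$4q\le g(h_k)+(1-q\mu_j)_+^2 .\tag{7}$$

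*Proof.* Write $h=h_k$ and $d=d_k$. Let $b$ be the length of a shortest vector of $\Lambda_k$, and put $y=2h/b^2$. Then $y\ge\sqrt3/2$, and $y\le2P/c$ by (4). Every point of the plane lies within $\frac12\sqrt{b^2+(2h/b)^2}$ of $\Lambda_k$, which proves (5). Since $P\le1.517^2$, we get $d^2\le1.163h$.

A shortest odd vector is primitive. So $X_k$ is a union of parallel rows at distance $h/d$ from one another. Along each row the points have spacing $d$ and alternate in colour.

Represent the given edge by the ball at infinity and a ball $F$ of colour $j$. The point $z(F)$ lies within $h/(2d)$ of some row. Its projection to that row is $(1-u)z_0+uz_1$, where $0\le u\le1$ and $z_0,z_1$ are consecutive points, with $z_1$ of colour $j$. By (1) and (3),
$$|z(F)-z_0|^2\ge q,\qquad |z(F)-z_1|^2\ge q(1+\mu_j).$$
Averaging with weights $1-u$ and $u$ gives
$$q+uq\mu_j\le u(1-u)d^2+h^2/(4d^2).$$

Let $0\le m\le\min(q\mu_j,1)$. Replace $q\mu_j$ by $m$ and maximize over $u$ to obtain
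$$4q\le h^2/d^2+(d-m/d)^2\le h^2/d^2+d^2-2m+m^2 .$$
Taking $m=0$ gives (6). By convexity in $d^2\in[1,1.163h]$, we have $h^2/d^2+d^2\le g(h)+1$. Taking $m=\min(q\mu_j,1)$ now gives (7). ∎

**Corollary 5.3.** *Let $j<k$, and suppose that $X_k$ is a lattice. Every $jk$-edge other than $e_{jk}$ satisfies*
$$\lambda^2\ge W/\sqrt{h_jh_k}$$
*with $W=1.95$. If $h_k\le1.517$, this holds with $W=2.29$. In particular, $e_{jk}$ is the only $jk$-edge with $\lambda=1$.*

*Proof.* Put $h=h_k$, $h'=h_j\ge h$, $\mu=c/h'-1$ and $q_0=\sqrt{hh'}/W$. The expression $4q-(1-q\mu)_+^2$ is strictly increasing in $q$. By (7), it suffices to show that
$$\Phi:=4q_0-(1-q_0\mu)_+^2\ \ge\ g(h).$$

For fixed $h$, the function $\Phi$ increases with $h'\in[h,c]$. This is clear where $q_0\mu\ge1$. Elsewhere
$$\frac{\partial\Phi}{\partial h'}=\frac{q_0\mu}{h'}\bigl(q_0(\mu+2)-1\bigr),\qquad q_0(\mu+2)\ge\frac{2\sqrt{ch}}{W}>1 .$$

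So we may take $h'=h$, and we need
$$4h/W-\bigl(1-(c-h)/W\bigr)^2\ge g(h).$$
The left side is concave and $g$ is convex, so it suffices to check endpoints.

- At $h=0.866$ the left side exceeds $1.4$ for both values of $W$, while $g<0.76$.
- At $h=1.517$ and $W=2.29$ the two sides are $2.381\ldots$ and $2.301\ldots$.
- At $h=1.843$ and $W=1.95$ they are $3.418\ldots$ and $3.396\ldots$.

The last assertion follows from $\sqrt{h_jh_k}\le\frac12(h_1+h_2)\le1.843$. ∎

**Lemma 5.4.** *The edge $e_{12}$ is $\iota$-invariant.*

*Proof.* Choose a row of the following table with $h_3\in[\alpha,\beta]$. Here $s=4.551-\alpha$, so that $h_1+h_2\le s$. The number $E$ is the area of the disc $D(0,\rho)$ with the discs $D(\pm1,r)$ removed. Explicitly,
$$E=\pi\rho^2-2(\rho^2\theta+r^2\theta'-\rho\sin\theta),\qquad \cos\theta=\frac{1+\rho^2-r^2}{2\rho},\quad\cos\theta'=\frac{1+r^2-\rho^2}{2r}.$$

| $[\alpha,\beta]$ | $r$ | $\rho$ | $s$ | $2\pi r^2+E$ exceeds |
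|---|---|---|---|---|
| $[1.26,\ 1.517]$ | $0.630$ | $0.56$ | $3.291$ | $3.31$ |
| $[1.13,\ 1.26]$ | $0.617$ | $0.65$ | $3.421$ | $3.43$ |
| $[0.98,\ 1.13]$ | $0.605$ | $0.74$ | $3.571$ | $3.59$ |
| $[0.866,\ 0.98]$ | $0.595$ | $0.81$ | $3.685$ | $3.74$ |

In each row,
$$2r^2\le c/s,\qquad 4\rho^2\le c/\beta,\qquad 2\pi r^2+E>s.$$
Also, every $13$-edge other than $e_{13}$ has $\lambda\ge r+\rho$. In the first row this follows from Corollary 5.3 and $h_1h_3\le2.589$. In the other rows it follows from (7), because $q=(r+\rho)^{-2}$ satisfies $4q>g(\beta)+(1-0.08q)^2$.

Suppose that $e_{12}$ is not invariant. View from $B_2$ with $B_3$ at $0$. There are balls of colour $1$ tangent to $B_2$ at all points of two distinct cosets $\pm v+\Lambda_2$. By (1), each such point has modulus either $1$ or at least $r+\rho$.

Each coset contains at most one point of modulus $1$. Indeed, two such points would both give the edge $e_{13}$. By Lemma 2.1 they would be negatives of each other, and the two cosets would coincide.

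Put $r_1=\min(r,\frac12\sqrt{c/h_1})$. By (3), the discs of radius $r_1$ about $\pm v$ embed disjointly in $\mathbb C/\Lambda_2$. By (4), the disc $D(0,\rho)$ also embeds. It meets at most two of the discs about the points of $\pm v+\Lambda_2$, and these are centred at distance $1$ from the origin. Hence
$$2h_2\ge2\pi r_1^2+E .$$

If $r_1=r$, this gives $2h_2>s$, which is impossible. Otherwise $h_1>c/(4r^2)\ge s/2$. The function $t+\pi c/(4t)$ is increasing for $t\ge1.44$, so
$$h_1+h_2\ \ge\ h_1+\frac{\pi c}{4h_1}+\frac E2\ \ge\ \frac c{4r^2}+\pi r^2+\frac E2\ >\ s .$$
This is again impossible. ∎

Thus $X_1,X_2,X_3$ are all lattices. By Corollary 5.3, any two tangent balls of colours $j\ne k$ represent $e_{jk}$.

## 6. A sharper volume estimate

**Lemma 6.1.** *We have $P<1.864$. If $P\ge1.77$, then $h_2<1.5$ and $h_1<1.6$.*

*Proof.* Rescale the three horocusps to volumes $1.95$, $1.95$ and $2.62$. Each is embedded on its own. Since $\sqrt{1.95\cdot2.62}<2.261<2.29$, Corollary 5.3 shows that two rescaled balls overlap only if they represent one of the edges $e_{jk}$. By inclusion–exclusion and (2), $\operatorname{vol}(M)\ge6.52-\pi S$, where
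$$S=\psi\Bigl(\frac{1.95}{\sqrt{h_1h_2}}\Bigr)+\psi\Bigl(\frac{2.261}{\sqrt{h_1h_3}}\Bigr)+\psi\Bigl(\frac{2.261}{\sqrt{h_2h_3}}\Bigr).$$
Hence $S>0.3776$. As $\psi$ is increasing on $[1,\infty)$, each of the following cases is impossible.

- If $P\ge1.864$, all three products are at least $1.864$, and $S<0.3751$.
- If $P\ge1.77$ and $h_2\ge1.5$, the products are at least $2.25$, $1.77$ and $1.77$, and $S<0.3760$.
- If $P\ge1.77$, $h_2<1.5$ and $h_1\ge1.6$, then $h_2\ge1.33$ and $h_3\ge1.18$. The products are at least $2.128$, $1.888$ and $1.77$, and $S<0.364$. ∎

**Lemma 6.2.** *Some ball $B_1$ of colour $1$ is tangent to both $B_2$ and $B_3$.*

*Proof.* Otherwise (1) gives $d_2,d_3>1$. Then $d_2$ is the $\lambda$-value of a $13$-edge other than $e_{13}$, and $d_3$ is that of a $12$-edge other than $e_{12}$. Applying (6) with $k=3$ and with $k=2$ gives
$$4-d_2^2d_3^2\ \le\ \min\bigl(h_3^2d_2^2/d_3^2,\ h_2^2d_3^2/d_2^2\bigr)\ \le\ P<1.864 .$$
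On the other hand, (5) and $P<1.864$ give $d_k^2\le1.063h_k$. So $d_2^2d_3^2<2.11$, a contradiction. ∎

Rotate each view from $B_k$ so that the centres of the other two of $B_1,B_2,B_3$ differ by $\pm1$. Then $1$ is a primitive odd vector of $X_k$, and the horizontal rows of $X_k$ have imaginary parts in $h_k\mathbb Z$.

The view from $B_k$ with $B_j$ at $0$ and the view from $B_j$ with $B_k$ at $0$ are related by $z\mapsto-1/z$. In the view from $B_3$ with $B_2$ at $0$,
$$T_3=U(\Lambda_3),\qquad T_2=L(\Lambda_2).\tag{8}$$

Replacing $M$ by its mirror image reflects all three lattices in the imaginary axis. We call this *reflecting*.

## 7. A relation between the lattices

**Lemma 7.1.** *Let $\zeta\in X_3$ and $\zeta'\in X_2$ be nonreal. Either $\zeta\zeta'=-2$ and exactly one of them is odd, or $|\zeta\zeta'+1|^2$ is at least the corresponding entry of this table.*

| | $\zeta'$ odd | $\zeta'$ even |
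|---|---|---|
| $\zeta$ odd | $c/h_1$ | $2.29/\sqrt{h_1h_3}$ |
| $\zeta$ even | $2.29/\sqrt{h_1h_2}$, provided $h_2\le1.517$ | $2.29/\sqrt{h_2h_3}$ |

*Proof.* View from $B_3$ with $B_2$ at $0$ and $B_1$ at $1$. Let $Q$ be the ball centred at $\zeta$. It is tangent to $B_3$, and has colour $1$ or $2$ according as $\zeta$ is odd or even. Let $Q'$ be the ball centred at $-1/\zeta'$. It is tangent to $B_2$, and has colour $1$ or $3$ according as $\zeta'$ is odd or even.

By (1), $\lambda(B_3,Q')=|\zeta'|$. If $Q\ne Q'$, then (1) also gives $\lambda(Q,Q')=|\zeta\zeta'+1|$.

Suppose that both numbers are odd. If $Q=Q'$, then $B_2$ is tangent to both $B_1$ and its $T_3$-translate $Q$. Lemma 2.1 gives $\zeta=-1$, which is real. So $Q\ne Q'$, and (3) applies.

In the other cases $Q$ and $Q'$ have different colours, and Corollary 5.3 applies unless they are tangent. Suppose that they are tangent and that $\zeta$ is even. Then $Q'$ is tangent to both $B_2$ and its $T_3$-translate $Q$. Lemma 2.1 gives $-1/\zeta'=\zeta/2$, so $\zeta\zeta'=-2$. If $\zeta'$ is even, the same argument applies in the view from $B_2$.

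Finally, if $\zeta\zeta'=-2$ and both numbers were even, then $U(\zeta)L(\zeta')\in\Gamma$ would have trace $0$. This is impossible because $\Gamma$ is torsion-free. ∎

**Proposition 7.2.** *There are $\zeta\in X_3$ and $\zeta'\in X_2$, exactly one of them odd, with $\operatorname{Im}\zeta=h_3$, $\operatorname{Im}\zeta'=h_2$ and $\zeta\zeta'=-2$.*

*Proof.* It suffices to find a pair with these imaginary parts that violates the lower bound of Lemma 7.1.

*Case 1: $h_2\le1.5$.* Every entry in the table of Lemma 7.1 is at least
$$\Theta=\min\bigl(c/h_1,\ 2.29/\sqrt{1.5h_1}\bigr).$$
For $\zeta=a+ih_3$ and $\zeta'=a'+ih_2$ we have
$$|\zeta\zeta'+1|^2=(P-1)^2+h_2^2a^2+h_3^2a'^2+2aa'+a^2a'^2 .\tag{9}$$

Choose $x,x'\in[0,1]$ with $x+ih_3\in X_3$ and $x'+ih_2\in X_2$. After reflecting, we may assume that $x+x'\le1$. Average (9) over the three choices
$$(a,a')=(x,x'),\quad(x-1,x'),\quad(x,x'-1),$$
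with weights $1-x-x'$, $x$ and $x'$. Writing $t=xx'$, the average is $(P-1)^2+N$, where
$$N=h_2^2\,x(1-x)+h_3^2\,x'(1-x')-2t+t(x+x'-3t).$$

The last two terms total at most $-t-3t^2\le-\frac74t+\frac3{64}$. Also $h_3^2\le h_2^2\le2.25$, and $P<1.864$ gives $h_2^2+h_3^2\le3.795$. Exchanging $x$ and $x'$ if necessary, we obtain
$$N\le2.25\,x(1-x)+1.545\,x'(1-x')-\tfrac74xx'+\tfrac3{64}.$$
This concave quadratic has maximum $0.7025\ldots$. So one of the three pairs satisfies $|\zeta\zeta'+1|^2<(P-1)^2+0.703$.

The following table shows that this is less than $\Theta$. Its three bounds on $h_1$ come from Lemma 6.1, from $h_1\le4.551-2\sqrt P$, and from Lemma 4.1.

| Range of $P$ | $h_1$ at most | $(P-1)^2+0.703$ at most | $\Theta$ at least |
|---|---|---|---|
| $[1.77,\ 1.864]$ | $1.6$ | $1.450$ | $1.478$ |
| $[1.61,\ 1.77]$ | $2.014$ | $1.296$ | $1.300$ |
| $[1.134,\ 1.61]$ | $2.421$ | $1.076$ | $1.082$ |

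*Case 2: $1.5<h_2\le1.843$.* By Lemma 6.1, $P<1.77$, so $h_3<1.18$. After reflecting, choose an odd $\zeta=u+ih_3\in X_3$ with $0\le u\le1$. Applying (4) to $\zeta-1$ gives
$$(1-u)^2>c/h_2-1.77^2/h_2^2>0.3542 .$$
Hence $u^2<0.1641$ and $n:=|\zeta|^2<1.56$.

Choose $\zeta'\in X_2$ with imaginary part $h_2$ and real part within $\frac12$ of $\operatorname{Re}(-1/\zeta)$. Then
$$\begin{aligned}|\zeta\zeta'+1|^2&\le n\Bigl(\tfrac14+(h_2-h_3/n)^2\Bigr)\\&=(P-1)^2+\tfrac14h_3^2+u^2\bigl(h_2^2+\tfrac14-\tfrac1n\bigr)\\&\le(P-1)^2+0.7833/h_2^2+0.1641\,(h_2^2-0.39)\\&<(P-1)^2+0.73 .\end{aligned}$$
The last step uses convexity in $h_2^2$ and the values at the two endpoints.

Since $\zeta$ is odd, the relevant lower bounds are $c/h_1$ and $2.29/\sqrt{h_1h_3}>1.42$.

- If $P\ge1.65$, then $h_2+h_3\ge2.6$. So $c/h_1>1.34$, while $(P-1)^2+0.73<1.33$.
- If $P<1.65$, then $h_1\le4.551-1.5-0.866$. So $c/h_1>1.19$, while $(P-1)^2+0.73<1.16$.

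In both cases the lower bound is violated. ∎

## 8. Proof of Theorem A

Of the two numbers in Proposition 7.2, call the odd one $\zeta\in X_m$ and the even one $\tau=-2/\zeta\in\Lambda_l$. Here $\{l,m\}=\{2,3\}$.

**Step 1: $\tau$ also lies in $\Lambda_1$.** View from $B_m$ with $B_l$ at $0$ and $B_1$ at $1$. Write $Q_w$ for the ball centred at $w\in X_m$.

Seen from $B_l$, the balls $Q_{\pm\zeta}$ have centres $\mp1/\zeta$, which differ by $\tau\in\Lambda_l$. So the pairs $(Q_0,Q_\zeta)$ and $(Q_0,Q_{-\zeta})$ are $\Gamma$-equivalent. Translating them by the even vectors $1-\zeta$ and $1+\zeta$ shows that $(Q_{1-\zeta},B_1)$ and $(Q_{1+\zeta},B_1)$ are equivalent. Seen from $B_1$, in the coordinate $-1/(z-1)$, the balls $Q_{1\mp\zeta}$ have centres $\pm1/\zeta$. Hence $\tau\in\Lambda_1$.

It follows that $h_l=\operatorname{Im}\tau$ is a positive integer multiple of $h_1$. So $h_l=h_1$. If $l=3$, all three volumes are equal, and we exchange the labels $2$ and $3$. After reflecting, we therefore have
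$$h_1=h_2=H,\qquad\tau=x+iH\in\Lambda_1\cap\Lambda_2,\qquad x\ge0 .$$
Moreover $\zeta=-2/\tau$ is odd in $X_3$, and
$$h_3=\frac{2H}{x^2+H^2},\qquad P=\frac{2H^2}{x^2+H^2}.$$

**Step 2: $1.31<H<1.5$ and $0.35<x<0.65$.** By (4), $|\tau|^2h_3>c$, which says that $H>1.31$. Applying (4) to $\zeta+1\in\Lambda_3$ gives $|\tau-2|^2H>c|\tau|^2$, that is,
$$4(1-x)H>(c-H)(x^2+H^2).\tag{10}$$

Suppose that $H\ge1.5$. Then $P<1.77$ by Lemma 6.1, so $x>0.36H$. Now (10) gives
$$4-1.44H-1.1296\,H(c-H)>0 .$$
This convex quadratic is negative at $H=1.5$ and at $H=1.843$, a contradiction. Thus $H<1.5$.

Next, $P<1.864$ gives $x>0.27H>0.35$. If $x\ge0.65$, the left side of (10) is at most $2.1$ and the right side exceeds $2.39$. So $x<0.65$.

**Step 3: $\tau=(1+\sqrt{-7})/2$.** The number $\eta=\tau-1$ is odd in $X_1$. So, in the view from $B_2$ with $B_1$ at $0$, there are balls of colour $3$ centred at $\pm1/\eta$. Each has $\lambda$-distance $|\eta|$ from $B_2$.

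Translate the ball at $1/\eta$ by $\tau\in\Lambda_2$, and compare it with the ball at $-1/\eta$. If they coincide, then $\tau\eta=-2$. Otherwise (1) and (3) give
$$|\eta|^2\,|\tau\eta+2|^2>c/h_3\ge c/H>1.74 .$$

However,
$$\tau\eta+2=\bigl(2-H^2-x(1-x)\bigr)+iH(2x-1).$$
By Step 2, the real part has absolute value at most $0.5$, the imaginary part has absolute value at most $0.45$, and $|\eta|^2<2.68$. Hence $|\eta|^2|\tau\eta+2|^2<1.22$.

So the two balls coincide. Thus $\tau^2-\tau+2=0$, and $\tau=\omega=(1+\sqrt{-7})/2$.

**Step 4: identifying $M$.** We now have $\zeta=\omega-1$ and $h_2=h_3=\sqrt7/2$. Both $\Lambda_2$ and $\Lambda_3$ contain $2$ and $\omega$, and both have covolume $\sqrt7$. Therefore
$$\Lambda_2=\Lambda_3=2\mathbb Z+\omega\mathbb Z=\omega\,\mathbb Z[\omega].$$

By Lemma 4.2 and (8), $\Gamma$ is generated by the matrices $U(a)$ and $L(a)$ with $a\in\omega\mathbb Z[\omega]$. So $\Gamma$ lies in the principal congruence subgroup of level $\omega$. By (F3), $M$ covers the magic manifold. Since $\operatorname{vol}(M)\le\operatorname{vol}(M_3)$, the covering is an isometry. ∎
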